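\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
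\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\wA}{\widetilde{A}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\hOm}{\widehat{\Omega}}

\begin{document}

\title[Exceptional zeros at every prime]{Non-critical exceptional zeros of $p$-adic $L$-functions\\ for CM fields at every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the exceptional zeros, at characters of finite order, of the $p$-adic $L$-function of a CM field with CM type $\Sigma$. The prime $p$ is arbitrary, and $\Sigma$ need not be $p$-ordinary. We prove the predicted lower bound for the order of vanishing and a $p$-adic class number formula. Assuming only the $\Sigma$--Leopoldt conjecture, we determine the exact order for every character, and we prove the leading term formula of B\"uy\"ukboduk and Sakamoto after multiplying over the Galois conjugates of the character. For quadratic characters this is the formula itself. For quartic CM fields at non-ordinary primes we also prove the required case of the $\Sigma$--Leopoldt conjecture for a large class of characters.
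\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be any prime number. We fix an isomorphism $j\colon\bC\to\bC_p$ and use it to identify the two fields. We write $\log_p$ and $\exp$ for the $p$-adic logarithm and exponential, and $\log$ for the real logarithm.

Let $k$ be a CM field, $\Sigma$ a CM type of $k$, and $\chi\neq1$ a character of $G_k$ of finite order, cutting out the field $L$. The $p$-adic $L$-function of $(k,\Sigma)$ interpolates critical Hecke $L$-values, and $\chi$ lies outside its range of interpolation. Perrin-Riou's conjectures \cite{PR} predict its value at $\chi$ in terms of units, unless an Euler factor in the interpolation formula vanishes there. Following Hida and Tilouine \cite[\S1.5]{HT}, one expects that the order of this \emph{non-critical exceptional zero} is the number $e$ of vanishing factors.

B\"uy\"ukboduk and Sakamoto \cite[Theorem 1.5]{BS} obtained a formula for the leading term of Katz's $p$-adic $L$-function \cite{Ka} along a $\bZ_p$-extension. They assume that $p$ is odd, totally split in $k$, unramified in $L$ and prime to $[L:k]$. They also assume the $\Sigma$--Leopoldt conjecture, the Rubin--Stark conjecture, the conjecture of Mazur--Rubin--Sano and an explicit reciprocity conjecture. In \cite{BS2} they deduce the order of vanishing from the main conjecture and the $\Sigma$--Leopoldt conjecture. Betina and Hsieh \cite{BH} proved that the zero exists. Under Leopoldt hypotheses and some restrictions on $p$, they also expressed the first derivative at an anticyclotomic $\chi$ through the value of an improved $p$-adic $L$-function; the relation of that value to a complex $L$-value is left as a conjecture.

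All of this work requires $\Sigma$ to be $p$-ordinary. Kings and Sprang \cite{KS2} have recently constructed $p$-adic Hecke $L$-functions at unramified non-ordinary primes. The aim of this article is to treat exceptional zeros at \emph{every} prime, and to do so without Rubin--Stark elements or main conjectures.

\subsection{Exceptional zeros for quartic CM fields}
We start with a case in which nothing conjectural remains. Let $[k:\bQ]=4$, and suppose that $p$ splits in the real quadratic subfield $k^+$. Suppose that one prime of $k^+$ above $p$ splits in $k$ as $\fp\fp^c$, and that a single prime $\fq$ lies above the other. No CM type is then ordinary. Let $\Sigma$ be one that induces $\fp$ and $\fq$.

Near $\chi$, the $p$-adic $L$-function is a power series $L^\chi_{p,\Sigma}(y)$ on a two-dimensional space $\ft$. This series, the ratio $\sR(\chi)$ of the $p$-adic to the complex regulator, and the $\cL$-invariant $\cL(\chi,y)$ are defined in \S\ref{ss:general}.

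\begin{theorem}\label{thm:quartic}
In this situation, assume that $\fp^c$ splits completely in $L$, that $L$ contains no CM field larger than $k$, and that $k_\fq$ does not embed in $\bQ_p(\chi)$.
\begin{itemize}
\item[i)] The series $L^\chi_{p,\Sigma}$ vanishes to order exactly one at $y=0$.
\item[ii)] If $\chi$ is quadratic and $p$ is unramified in $L$, then its linear term is
\[
-\cL(\chi,y)\Bigl(1-\frac{\chi(\fp)}{p}\Bigr)\Bigl(1-\frac{\chi(\fq)}{p^2}\Bigr)\,\sR(\chi)\,\frac{L''(\chi,0)}{2}.
\]
\end{itemize}
\end{theorem}

The condition on $k_\fq$ is automatic for quadratic $\chi$. The theorem follows from Theorem~\ref{thm:main} and Proposition~\ref{prop:leopoldt}.

\subsection{Notation}\label{ss:notation}
From now on $k$ is any CM field, of degree $2g$, and $\Sigma\subset\Hom(k,\bC)$ is any CM type. The letter $K$ denotes a finite extension of $k$, of degree $2d$ over $\bQ$. Let $\Sigma_K=\{\sigma_1,\dots,\sigma_d\}$ be the set of its embeddings above $\Sigma$. For $z\in\bC^{\Sigma_K}\supset K$ put $N(z)=\prod_\sigma z_\sigma$. The norm of an ideal $\fa$ is $\bN\fa$.

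Let $P=P_K$ be the set of primes above $p$ induced by $\Sigma_K$, and let $P^{\et}$ be the set of the other primes above $p$. A prime in $P$ is \emph{mixed} if it is also induced by an embedding outside $\Sigma_K$. Thus $\Sigma$ is ordinary exactly when there is no mixed prime. In that case $P$ and $P^{\et}$ are the sets called $\Sigma$ and $\Sigma^c$ in \cite{BS}. For a finite set $S$ of primes we put $K_S=\prod_{w\in S}K_w$, and $\cO_{K,S}$ is the ring of $S$-integers. We also put $\cO_P=\prod_{w\in P}\cO_w$.

The \emph{$\Sigma$--Leopoldt conjecture for $K$} asserts that $(\log_p\sigma)_{\sigma\in\Sigma_K}\colon\bC_p\otimes\cO_K^\times\to\bC_p^{\Sigma_K}$ is injective.

Characters of $G_K$ are viewed on the finite id\`eles, a uniformizer $\varpi_w$ corresponding to an arithmetic Frobenius. A \emph{Hecke character of weight $m$} is a locally constant character $\psi$ of the finite id\`eles with $\psi(\alpha)=N(\alpha)^{-m}$ for $\alpha\in K^\times$. Its $p$-adic avatar is $\widehat\psi(x)=\psi(x)N(x_p)^m$. We put $\psi(w)=\psi(\varpi_w)$ if $\psi$ is unramified at $w$, and $\psi(w)=0$ otherwise. For $m\geq3$ the Euler product $L(\psi,0)=\prod_w(1-\psi(w))^{-1}$ converges absolutely. A subscript $S$ on a complex $L$-function means that the factors at $S$ are omitted.

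Fix an isomorphism $\mathbf e\colon\bQ_p/\bZ_p\to\mu_{p^\infty}$, and set
\[
\sE_P(\psi)=\prod_{w\in P}\frac{1-\psi^{-1}(w)/\bN w}{\epsilon(\psi_w,\mathbf e\circ\Tr,dx_w)}.
\]
Here $\epsilon$ is the local constant of \cite{De}, and $dx_w$ gives volume one to the inverse different. The denominator is $1$ if $\psi_w=1$, or if $\psi_w$ and $K_w/\bQ_p$ are both unramified.

Since $N(\cO_k^\times)$ is finite, there is a unique continuous homomorphism $y_0\colon G_k\to\bC_p$ which is unramified outside $P$ and equals $\log_pN$ on $\cO_P^\times$. If $v\notin P$ and $v^h=(\pi)$, then $N(\pi)$ is a $p$-adic unit of complex absolute value greater than one. Hence
\begin{equation}\label{eq:y0}
y_0(\varpi_v)=-h^{-1}\log_pN(\pi)\neq0 .
\end{equation}
Fix an unramified Hecke character $\psi_0$ of $k$, of weight $m_0\geq3$, with $\widehat\psi_0=\exp(m_0y_0)$ and $m_0y_0(G_k)\subset p^2\cO_{\bC_p}$. Let $\Gamma^\circ$ be the Galois group of the compositum of the $\bZ_p$-extensions of $k$ that are unramified at the mixed primes. Put
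\[
\ft=\bC_p\,y_0+\Hom_{\rm cts}(\Gamma^\circ,\bC_p).
\]
In the ordinary case $\ft$ contains the direction of every $\bZ_p$-extension. We use the same letter for $y\in\ft$ and for its restriction to $G_K$, and $y_w$ is its component on $K_w^\times$.

\subsection{Results in the general case}\label{ss:general}
In Section~\ref{sec:L} we construct a function $L_p$ of the characters $\chi^{-1}\nu\widehat\psi_0^{\,s}$, where $\nu$ is a continuous character of $\Gamma^\circ$ and $s\in\cO_{\bC_p}$. It is characterized by
\begin{equation}\label{eq:interp-intro}
L_p(\widehat\psi)=\Omega^m\,\Gamma(m)^g\,\sE_P(\psi)\prod_{v\in P^{\et}}(1-\psi(v))\cdot L(\psi,0)
\end{equation}
for $\psi=\chi^{-1}\nu\psi_0^s$ of weight $m=m_0s$, with $\nu$ of finite order and $s$ a positive integer. Here $\Omega\in\bC_p^\times$ is a ratio of $p$-adic and complex periods. For $y\in\ft$ near $0$ we put
\[
L^\chi_{p,\Sigma}(y)=L_p(\chi^{-1}\exp y).
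\]

Let $V$ be the set of primes in $P^{\et}$ that split completely in $L$, and let $e=\#V$. Extend each $\sigma\in\Sigma$ and each $v\in V$ to $L$. For a basis $u_1,\dots,u_g$ of $(\bC_p\otimes\cO_L^\times)^\chi$ put
\[
\sR(\chi)=\det(\log_p\sigma u_i)_{\sigma,i}\big/\det(\log|\sigma u_i|^2)_{\sigma,i}.
\]
Suppose that $\sR(\chi)\neq0$. Then the common kernel of the $\log_p\sigma$ on $(\bC_p\otimes\cO_{L,V}^\times)^\chi$ has dimension $e$. For a basis $x_1,\dots,x_e$ of it we put
\[
\cL(\chi,y)=\det(y_v(x_i))_{v,i}\big/\det(\ord_v(x_i))_{v,i}.
\]
In the ordinary case this is the $\cL$-invariant of \cite[\S5]{BS}, evaluated on $y$. As usual, $L^*(\chi,0)$ is the leading coefficient of $L(\chi,s)$ at $s=0$.

\begin{theorem}[Leading terms at every prime]\label{thm:main}
Let $p$, $k$, $\Sigma$ and $\chi\neq1$ be arbitrary.
\begin{itemize}
\item[i)] The series $L^\chi_{p,\Sigma}$ vanishes to order at least $e$ at $y=0$.
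\end{itemize}
Let $L^{\chi,(e)}_{p,\Sigma}$ be its homogeneous part of degree $e$, and assume the $\Sigma$--Leopoldt conjecture for $L$.
\begin{itemize}
\item[ii)] We have $L^{\chi,(e)}_{p,\Sigma}(y_0)\neq0$. In particular, the order of vanishing is exactly $e$.
\item[iii)] For every $y\in\ft$, the formula
\begin{equation}\label{eq:main}
L^{\chi,(e)}_{p,\Sigma}(y)=(-1)^e\,\cL(\chi,y)\;\sE_P(\chi^{-1})\prod_{v\in P^{\et}\setminus V}(1-\chi^{-1}(v))\cdot\sR(\chi)\,L^*(\chi^{-1},0)
\end{equation}
holds after each side is multiplied over the $\Gal(\overline\bQ/\bQ)$-conjugates of $\chi$. In particular, it holds as it stands when $\chi$ is quadratic.
\end{itemize}
\end{theorem}

Theorem~\ref{thm:artin} extends this to Artin characters. Both results rest on an unconditional leading term formula for the trivial character of an arbitrary $K$ (Theorem~\ref{thm:zeta}). Its simplest case is an analogue of Colmez's residue formula \cite{Co}. Let $\zeta_{K,p}$ be the $p$-adic meromorphic function near $0$ whose value at $m=m_0s$, for positive integers $s$, is $\Omega^{m[K:k]}\Gamma(m)^d\,\sE_P(\psi)L(\psi,0)$ with $\psi=\psi_0^s\circ N_{K/k}$.

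\begin{corollary}[$p$-adic class number formula]\label{cor:residue}
For every prime $p$ and every finite extension $K/k$,
\[
\lim_{m\to0}m\,\zeta_{K,p}(m)=-\frac{h_K\,R_{p,\Sigma}(K)}{w_K}\prod_{w\in P}\Bigl(1-\frac1{\bN w}\Bigr).
\]
Here $h_K$ is the class number, $w_K$ is the number of roots of unity, and $R_{p,\Sigma}(K)=\det(\log_p\sigma_iu_l)_{i,l<d}$ for fundamental units with $\det(\log|\sigma_iu_l|)_{i,l<d}>0$. Thus $\zeta_{K,p}$ has a pole at $0$ if and only if the $\Sigma$--Leopoldt conjecture holds for $K$.
\end{corollary}

\begin{remark}\label{rem:katz}
In the setting of \cite{BS}, Katz's function satisfies \eqref{eq:interp-intro} with its own periods and with an extra constant factor $|D_{k^+}|^{-1/2}$. The choice of period does not affect leading terms. Indeed, the ratio of two interpolating functions with different periods is meromorphic and multiplicative in $s$, so it equals $1$ at $s=0$.

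Theorem~\ref{thm:main}(ii) therefore answers the question of Hida and Tilouine under the $\Sigma$--Leopoldt conjecture for $L$ alone. Formula \eqref{eq:main} is that of \cite[Theorem 1.5]{BS}, and part (iii) shows that the factor $|D_{k^+}|^{-1/2}$ should be left out of the normalization used there.
\end{remark}

\begin{remark}
We do not prove \eqref{eq:main} for an individual character of order greater than $2$. Its truth for all $j$ would imply that $L^*(\chi^{-1},0)$ is an algebraic multiple of the complex regulator, as predicted by Stark's conjecture.

We assume the $\Sigma$--Leopoldt conjecture for the whole field $L$, whereas \cite{BS} uses only its $\chi$-part. As in \cite[Lemma 1.2.1]{HT}, it follows from the conjectured algebraic independence of $p$-adic logarithms. A proposed proof of that conjecture is reported in \cite{Fe}; we do not rely on it.
\end{remark}

\begin{remark}
The proof combines several known ideas.
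\begin{itemize}
\item[i)] Equivariant coherent cohomology of CM abelian schemes was introduced into this subject by Kings and Sprang \cite{KS1}; see also \cite{BCG}. In \cite{KS2} they combine it with an extension of the $p$-adic Fourier theory of Schneider and Teitelbaum \cite{ST}. Our $p$-adic $L$-function is a version of theirs. We construct it afresh because we need equivariance for $S$-units and we allow ramified $p$.
\item[ii)] The description of exceptional zeros by cup products in the cohomology of $S$-units is due to Spie\ss\ \cite{Sp} and Dasgupta--Spie\ss\ \cite{DS} for totally real fields; see also Hirose \cite{Hi}.
\end{itemize}
The step that produces the regulator is the following. The boundary of the Eisenstein class is the equivariant cycle class of the origin in the formal group (Proposition~\ref{prop:boundary}). Whatever the slopes of the formal group, the Fourier transform turns this class into a cup product of $p$-adic logarithms (Proposition~\ref{prop:local}).
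\end{remark}

\section{Eisenstein classes}\label{sec:eis}

In this section we construct a cohomology class for a group of $S$-units, and compute its boundary and its complex values.

Fix $K$ and a non-empty set $S=\{w_0,\dots,w_r\}$ of primes of $K$ disjoint from $P$. Put $U=\cO_{K,S}^\times$ and $\Delta=\cO_K^\times$; their ranks are $d+r$ and $d-1$. We orient $\Delta$ as in Corollary~\ref{cor:residue}. We orient $U$ by requiring the determinant of the functionals $\log|\sigma_1\cdot|^2,\dots,\log|\sigma_d\cdot|^2,\log|\cdot|_{w_1},\dots,\log|\cdot|_{w_r}$ to be positive. The fundamental class $[U]\in H_{d+r}(U,\bQ)$ is that of a torsion-free subgroup of finite index, divided by the index. The same convention applies to $\Delta$ and its subgroups of finite index.

\emph{Throughout the paper, $\pm$ denotes a sign that depends only on $d$ and $r$.} The one sign that survives in our formulae is determined in \S\ref{ss:sign}.

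\subsection{Construction}
Let $W\subset\bC_p$ be a complete discrete valuation ring with algebraically closed residue field, over which $\bC^\Sigma/\cO_k$ and its $\cO_k$-action extend to an abelian scheme $A_0$. For a fractional ideal $\fb$ of $K$ put $A_\fb=\fb\otimes_{\cO_k}A_0$. Then $A_\fb(\bC)=\bC^{\Sigma_K}/\fb$, with torsion subgroup $K/\fb$. The group $A_\fb[w^\infty]$ has height one over $\cO_w$. It is therefore connected for $w\in P$ and \'etale for $w\notin P$.

Fix a fractional ideal $\fa$ and an integral ideal $\fc\neq\cO_K$, both prime to $S$ and to $p$. Let
\[
\wA=\varprojlim_\fn A_{\fa\fn},
\]
where $\fn$ runs through the integral ideals supported on $S$. The transition maps are finite \'etale, and $U$ acts on the scheme $\wA$ by automorphisms.

All the $A_{\fa\fn}$ have the same formal group $\cG$. Let $\hO\cong W[[X_1,\dots,X_d]]$ be its ring of functions, and let $\hOm$ be the $\hO$-module of its differential forms of degree $d$. The $\fc$-torsion $D\subset\wA$ is a disjoint union of $\bN\fc$ sections. We shall use the $U$-invariant divisor of degree zero
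\[
f=\bN\fc\cdot[0]-\sum_{x\in D}[x],
\]
which we also regard as a function on $D$ and as a linear form $W^D\to W$.

Let $B$ be $K_S$ or $K_S^\circ:=K_S\setminus\{0\}$. For a compact open set $C\subset B$, the product $C\times\cG[p^n]$ is a closed subscheme of $\wA$. It is the preimage of a finite flat subscheme of some $A_{\fa\fn}$. Let $\RG_B$ denote cohomology with supports in this family. Using equivariant flasque resolutions, we regard all complexes as objects of the derived category of $W[U]$-modules.

The scheme $\cG[p^n]$ is a finite flat complete intersection of codimension $d$, with ideal $I_n\subset\hO$, say. Its local cohomology lies in degree $d$, and the residue pairing identifies it with $\varinjlim_i\Hom_W(\hOm/I_n^i\hOm,W)$. Let $\cT_0$ be the union of these modules over $n$. It is a free $W$-module with dual $\hOm$. Since cohomology commutes with the limit defining $\wA$, we obtain
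\[
\RG_B(\wA,\cO)=\cT(B)[-d],\qquad\cT(B):=C_c^\infty(B,W)\otimes_W\cT_0 .
\]
The dual $\cM(B)=\Hom_W(\cT(B),W)$ is the module of $\hOm$-valued measures on $B$. As $\cT(B)$ is free over $W$, we have $\Ext^i_{W[U]}(\cT(B),W)=H^i(U,\cM(B))$.

Let $\cI_D$ be the ideal sheaf of $D$. There is an exact triangle
\begin{equation}\label{eq:triangle}
W^D[-1]\longrightarrow\RG(\wA,\cI_D)\longrightarrow\RG(\wA,\cO)\longrightarrow W^D .
\end{equation}

\begin{lemma}
There is a unique $\tilde f\in\Hom(\RG(\wA,\cI_D),W[-1])\otimes\bQ$ which restricts to $f$ on $W^D[-1]$.
\end{lemma}

\begin{proof}
Since $S\neq\emptyset$, there is $u\in U$ with $|\sigma u|>1$ for all $\sigma$. For $q>0$ the module $H^q(\wA,\cO)$ is torsion-free of finite rank, and the eigenvalues of $u^*$ on it are products of $q$ of the numbers $\overline{\sigma u}$. So it is killed by $Q(u)$ for some $Q\in\bZ[X]$ with $Q(1)\neq0$. The groups $\Ext^i_{W[U]}(H^q(\wA,\cO),W)$ are killed by $Q(u)$ and by $u-1$, hence by $Q(1)$. Therefore
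\[
\Hom(\RG(\wA,\cO),W[i])\otimes\bQ=H^i(U,W)\otimes\bQ .
\]
Apply this to \eqref{eq:triangle}. The case $i=-1$ gives uniqueness. The case $i=0$ shows that the obstruction to existence is $\deg f$, which is zero.
\end{proof}

\begin{definition}
The supports defining $\RG_{K_S^\circ}$ do not meet $D$. We define $\Eis_\fa\in H^{d-1}(U,\cM(K_S^\circ))\otimes\bQ$ as the composite
\[
\cT(K_S^\circ)[-d]=\RG_{K_S^\circ}(\wA,\cI_D)\longrightarrow\RG(\wA,\cI_D)\xrightarrow{\ \tilde f\ }W[-1].
\]
\end{definition}

\subsection{The boundary}
Forgetting supports and evaluating at the origin gives a morphism $\cT_0[-d]\to\hO\to W$. Let $\cl\in H^d(U,\hOm)$ be the corresponding class. Let $\partial$ be the connecting homomorphism of
\begin{equation}\label{eq:measures}
0\longrightarrow\hOm\longrightarrow\cM(K_S)\longrightarrow\cM(K_S^\circ)\longrightarrow0 .
\end{equation}

\begin{proposition}\label{prop:boundary}
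We have $\partial\Eis_\fa=\pm(\bN\fc-1)\,\cl$.
\end{proposition}

\begin{proof}
Put $F=\RG_{K_S}(\wA,\cI_D)$. The zero section is one of the supports, and the other sections in $D$ meet none of them. So we have morphisms
\[
\alpha\colon W[-1]\to F,\qquad\beta\colon\cT(K_S^\circ)[-d]\to F,
\]
with $\tilde f\alpha=f(0)=\bN\fc-1$ and $\tilde f\beta=\Eis_\fa$.

The cone of $\alpha$ is $\cT(K_S)[-d]$, so the cone of $(\alpha,\beta)$ is $\cT_0[-d]$. Restriction along $\operatorname{Spec}\hO\to\wA$ identifies the cone of $\beta$ with the local cohomology complex of $\ker(\hO\to W)$. It follows that the boundary morphism
\[
\cT_0[-d]\longrightarrow W\oplus\cT(K_S^\circ)[1-d]
\]
has first component $\pm\cl$. Its second component is $\pm$ the class of the extension $0\to\cT(K_S^\circ)\to\cT(K_S)\to\cT_0\to0$, whose dual is \eqref{eq:measures}. The composite of the boundary morphism with $(\alpha,\beta)[1]$ is zero. Composing further with $\tilde f$ gives the assertion.
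\end{proof}

\subsection{Complex values}
Let $m\geq3$, and let $\Delta'\subset\Delta$ have finite index. Let $\varphi$ be a finitely supported complex function on the group $K_S/\fn\times K_P/\cO_P$ of torsion points of $A_{\fa\fn}$. Assume that $\varphi$ vanishes on $0\times K_P/\cO_P$, and that $\varphi(ux)=N(u)^m\varphi(x)$ for $u\in\Delta'$. The local cohomology class
\[
\gamma_\varphi=\sum_x\varphi(x)\bigl[N(z-x)^{-m}\bigr]\in\cT(K_S^\circ)\otimes_W\bC
\]
is then $\Delta'$-invariant, and it gives a class $\Eis_\fa(\gamma_\varphi)\in H^{d-1}(\Delta',\bC)$. For $\lambda\in\fc^{-1}\fa\cO_{K,S\cup P}$ we define $f(\lambda)$ and $\varphi(\lambda)$ through the corresponding primary components of $\lambda\bmod\fa\fn$.

\begin{proposition}\label{prop:complex}
With $\lambda\neq0$ running through $\fc^{-1}\fa\cO_{K,S\cup P}$ modulo $\Delta'$, we have
\[
\bigl\langle\Eis_\fa(\gamma_\varphi),[\Delta']\bigr\rangle=\pm\sum_\lambda f(\lambda)\varphi(\lambda)N(-\lambda)^{-m}.
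\]
\end{proposition}

\begin{proof}
Let $A=A_{\fa\fn}(\bC)$, and let $A'\subset A$ be the complement of the support of $\varphi$. By GAGA we may compute the image of $\gamma_\varphi$ in $H^d(A,\Delta';\cI_D)$ analytically. Suppose that $\cK\in H^{d-1}(A',\Delta';\cO)$ has boundary $\pm\gamma_\varphi$. Then this image is $\pm$ the coboundary of $\cK|_D\in H^{d-1}(\Delta',\bC^D)$, and so
\begin{equation}\label{eq:linking}
\Eis_\fa(\gamma_\varphi)=\pm f(\cK|_D).
\end{equation}
Local cohomology lies in the single degree $d$, so the boundary of $\cK$ can be computed after forgetting $\Delta'$.

Let $u\in\Delta'$ act on $\cX=\bR_{>0}^d/\bR_{>0}$ by $\rho_i\mapsto|\sigma_iu|^{-2}\rho_i$. The action is proper and cocompact, and $\cX$ is contractible. Hence $H^*(A',\Delta';\cO)$ is computed by the invariant smooth forms on $A'\times\cX$ modulo the $dz_i$. Put $s_i=\rho_i\bar z_i$, and consider the Cauchy--Fantappi\`e form
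\[
\omega_m=\frac{\Gamma(md)}{\Gamma(m)^d}\,\frac{(s_1\cdots s_d)^{m-1}\sum_i(-1)^{i-1}s_i\,ds_1\wedge\cdots\widehat{ds_i}\cdots\wedge ds_d}{(s_1z_1+\dots+s_dz_d)^{md}}
\]
on $(\bC^d\setminus0)\times\cX$. The numbers $\xi_i=s_iz_i/\sum_ls_lz_l$ define a point of the standard simplex. Where $N(z)\neq0$, the form $\omega_m$ is $N(z)^{-m}$ times the pull-back of the form of total mass one on the simplex with density proportional to $(\xi_1\cdots\xi_d)^{m-1}$. This has three consequences.
\begin{itemize}
\item[a)] The form $\omega_m$ is closed modulo the $dz_i$, and $u^*\omega_m=N(u)^{-m}\omega_m$.
\item[b)] For fixed $\rho$, its boundary at the origin is $\pm[N(z)^{-m}]$. Indeed, a sphere $\sum\rho_i|z_i|^2=\text{const}$ is fibred in tori over the open simplex, and Cauchy's formula applies on each torus.
\item[c)] For fixed $z$ with $N(z)\neq0$, the map $\xi$ is a diffeomorphism from $\cX$ onto the open simplex. So $\int_\cX\omega_m=\pm N(z)^{-m}$.
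\end{itemize}

The coefficients of $\omega_m$ and their derivatives are $O(|z|^{-md})$ at infinity, locally uniformly in $\rho$. Since $md>2d$, the series
\[
\cK=\sum_{\lambda\in\fa\cO_{K,S\cup P}}\varphi(\lambda)\,\omega_m(z-\lambda,\rho)
\]
converges. By a) and b) it defines a class with boundary $\pm\gamma_\varphi$. Now integrate \eqref{eq:linking} over $\cX/\Delta'$, unfold, and use c) and the fact that $f$ is even.
\end{proof}

\section{The Fourier transform}\label{sec:fourier}

In this section we view forms on $\cG$ as distributions, and evaluate the class $\cl$ on one particular test function.

\subsection{Construction}
Let $T=\Hom(\cG_{\cO_{\bC_p}},\widehat{\mathbb G}_m)$. We identify $T$ with the inverse different in $K_P$, by requiring $t(x)=\mathbf e(\Tr tx)$ on torsion points $x\in K_P/\cO_P$. Let $T^\times$ be the set of generators of the $\cO_P$-module $T$.

Let $\cH$ be the Fr\'echet algebra of functions on the rigid generic fibre $\cG^{\rm rig}$ over $\bC_p$. Through the logarithm of $\cG$, the coordinates $z_\sigma$ on the Lie algebra become elements of $\cH$. Thus $\hOm\subset\cH\,dz$, where $dz=\bigwedge_\sigma dz_\sigma$.

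For $t\in T$ write $\log_pt(\cdot)=\sum_\sigma t_\sigma z_\sigma$. The map $t\mapsto(t_\sigma)_\sigma$ is $\cO_P$-linear, and its image spans $\bC_p^{\Sigma_K}$ by \cite{Ta}. Hence
\[
t_\sigma=-\sigma(t)/\Omega_\sigma\qquad\text{with }\Omega_\sigma\in\bC_p^\times .
\]
Since $\cG=\cO_K\otimes_{\cO_k}\widehat A_0$ and the trace is transitive, $\Omega_\sigma$ depends only on $\sigma|_k$. So $\Omega_K:=\prod_\sigma\Omega_\sigma$ equals $\Omega^{[K:k]}$, where $\Omega=\Omega_k$.

Let $C^{\rm an}$ be the space of functions on $T$ that are locally given by power series in the $t_\sigma$. For a locally constant $h$ put $\hat h(x)=\int_Th(t)\,t(-x)$, the integral being taken for the Haar measure of total mass one. Then $h(t)=\sum_{x\in K_P/\cO_P}\hat h(x)\,t(x)$.

\begin{lemma}[cf.\ \cite{ST,KS2}]\label{lem:fourier}
There is a continuous pairing $\cH\times C^{\rm an}\to\bC_p$, compatible with the action of $\cO_P^\times$, such that
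\[
\langle z_\sigma F,h\rangle=\langle F,\partial h/\partial t_\sigma\rangle,\qquad\langle\partial F/\partial z_\sigma,h\rangle=\langle F,t_\sigma h\rangle,
\]
and such that $\langle F,h\rangle=\sum_x\hat h(x)F(x)$ when $h$ is locally constant.
\end{lemma}

\begin{proof}
The continuous characters of $T$ form an open polydisc $\widehat T$. By Amice's theorem, $\cO(\widehat T)$ is the algebra of locally analytic distributions on $T$. The natural map identifies $\cG^{\rm rig}$ with the closed subspace of $\widehat T$ on which the derivative of the character is a linear combination of the $t_\sigma$; see \cite{Ta,Fa} or \cite[\S5]{SW}. This subspace is cut out by the derivatives at $0$ in the directions of the embeddings of $K_P$ outside $\Sigma_K$. As $\widehat T$ is a Stein space, $\cH$ is the quotient of $\cO(\widehat T)$ by the ideal that these derivatives generate. This ideal annihilates $C^{\rm an}$, which gives the pairing. The three formulae are the usual ones for the Amice transform.
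\end{proof}

Put $dt=\bigwedge_\sigma dt_\sigma$ and $\langle F\,dz,h\,dt\rangle=\langle F,h\rangle$. This pairing is $U$-invariant, where $u$ acts on forms on $T$ by the substitution $t\mapsto ut$.

Write $C_c(B)$ for the continuous $\bC_p$-valued functions on $B$ with compact support. Since $\hOm$ is bounded in $\cH\,dz$, an element of $\cM(B)$ and an element of $C^{\rm an}dt$ give a bounded measure on $B$. We thus have a $U$-invariant pairing
\begin{equation}\label{eq:pairing}
\cM(B)\times\bigl(C_c(B)\otimes C^{\rm an}dt\bigr)\longrightarrow\bC_p .
\end{equation}

\subsection{The class of the origin}
For a character $\phi$ whose restriction $\phi_P$ to $K_P^\times$ is locally analytic in the $\sigma\in\Sigma_K$, put
\[
\eta_\phi=\mathbf 1_{T^\times}(t)\,\phi_P(t)\,\frac{dt}{\prod_\sigma t_\sigma}\in C^{\rm an}dt .
\]
Then $u\eta_\phi=\phi_P(u)\eta_\phi$ for $u\in U$. In particular, $\eta_1$ is invariant.

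\begin{proposition}\label{prop:local}
In $H^d(U,\bC_p)$ we have
\[
\langle\cl,\eta_1\rangle=\pm\,\sE_P(1)\cdot\log_p\sigma_1\cup\dots\cup\log_p\sigma_d .
\]
\end{proposition}

\begin{proof}
The morphism defining $\cl$ is $\hO$-linear. Its $W$-dual is therefore an element of $\Ext^d_{\hO\rtimes U}(W,\hOm)$, which gives $\cl$ when the $\hO$-action is forgotten. The groups $\Ext^i_{\hO}(W,\hOm)$ vanish for $i<d$, so this element is determined by its image in $\Ext^d_{\hO}(W,\hOm)$. By local duality, that image is $\pm$ the class of the Koszul complex of $X_1,\dots,X_d$. The $X_i$ form a regular sequence in $\cH$, with quotient $\bC_p$. So we may extend scalars to $\cH$, where the same characterization holds. Moreover, the Koszul class does not depend on the choice of parameters at the origin.

The map $(z_\sigma)\colon\cG^{\rm rig}\to\mathbb A^d$ is \'etale, and its zeros are the torsion points. Let $\cH^i$ denote the space of $i$-forms on $\cG^{\rm rig}$. Contraction with $\sum_\sigma z_\sigma\,\partial/\partial z_\sigma$ gives an exact $U$-equivariant Koszul complex
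\begin{equation}\label{eq:koszul}
0\to\cH^d\to\dots\to\cH^1\to\cH\to\cH/(z_\sigma)_\sigma\to0 .
\end{equation}
Its last term is the ring of all functions on the torsion points. The characteristic function $\delta$ of the origin spans an invariant direct summand of it. By the preceding paragraph, the image of $\cl$ in $H^d(U,\cH^d)$ is $\pm$ the image of $\delta$ under the iterated connecting map of \eqref{eq:koszul}.

By Lemma~\ref{lem:fourier}, the complex \eqref{eq:koszul} is paired with the de Rham complex of $C^{\rm an}$ in the variables $t_\sigma$. Consider the complex
\[
E=\bigotimes_{\sigma\in\Sigma_K}\Bigl[\bC_p\oplus\bC_p\log_pt_\sigma\xrightarrow{\ d\ }\bC_p\,\frac{dt_\sigma}{t_\sigma}\Bigr].
\]
It is a resolution of $\bC_p$. Multiplication by $\mathbf 1_{T^\times}$ maps it equivariantly to the de Rham complex, and takes the generator of its top term to $\eta_1$. The factor at $\sigma$ has extension class $\pm\log_p\sigma\in H^1(U,\bC_p)$. So the iterated connecting map of $E$ takes the top generator to $\pm\log_p\sigma_1\cup\dots\cup\log_p\sigma_d$.

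The connecting maps of paired complexes are adjoint up to sign. It remains to note that
\[
\langle\delta,\mathbf 1_{T^\times}\rangle=\operatorname{vol}(T^\times)=\prod_{w\in P}(1-\bN w^{-1})=\sE_P(1).\qedhere
\]
\end{proof}

\section{Non-critical exceptional zeros of the $p$-adic $L$-function}\label{sec:L}

We now define the $p$-adic $L$-function, prove its interpolation property, and bound its order of vanishing from below.

Let $\chi$ be a character of $G_K$ of finite order, possibly trivial. Assume that $S$ contains $P^{\et}$ and every prime outside $P$ at which $\chi$ ramifies. We consider the characters
\[
\phi=\chi^{-1}\cdot(\nu\widehat\psi_0^{\,s})|_{G_K},\qquad\nu\in\Hom_{\rm cts}(\Gamma^\circ,\bC_p^\times),\quad s\in\cO_{\bC_p}.
\]

\subsection{Construction and interpolation}
For $w\in S$, let $a\in K_w^\times$ act on functions by $(a*h)(x)=\phi_w(a)^{-1}h(a^{-1}x)$. Then
\[
\vartheta_w(a)=(1-a)*(\mathbf 1_{\cO_w}\phi_w^{-1})=(\mathbf 1_{\cO_w}-\mathbf 1_{a\cO_w})\,\phi_w^{-1}
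\]
is a $1$-cocycle with values in $C_c(K_w^\times)$. Since $\phi_S\phi_P=1$ on $U$, the map $h\mapsto h\otimes\eta_\phi$ takes the action $*$ to the natural action of $U$. Using \eqref{eq:pairing}, we may therefore put
\begin{equation}\label{eq:Z}
Z_\fa(\phi)=\bigl\langle\Eis_\fa\cup(\vartheta_{w_0}\cup\dots\cup\vartheta_{w_r}\otimes\eta_\phi),[U]\bigr\rangle .
\end{equation}

Let $\cF\subset K_S^\times$ be the preimage of a set of representatives for $\bZ^S/(U/\Delta)$ under the valuation map. For $\phi=1$, the cup product of the $\vartheta_w$ comes from the standard generator of $H^{r+1}(\bZ^S,\bZ[\bZ^S])$. By Poincar\'e duality and Shapiro's lemma, its cap product with $[U]$ is $\pm$ the corestriction of $[\Delta]\otimes\mathbf 1_\cF$. Applying the equivariant map $h\mapsto h\phi_S^{-1}\otimes\eta_\phi$, we find for every $\phi$ that
\begin{equation}\label{eq:ZDelta}
Z_\fa(\phi)=\pm\bigl\langle\Eis_\fa(\mathbf 1_\cF\phi_S^{-1}\otimes\eta_\phi),[\Delta]\bigr\rangle .
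\end{equation}

Let $\mathbb I$ be the ring of functions $\sum_ia_i(\nu)s^i$, where the $a_i$ are bounded measures on $\Gamma^\circ$ whose norms tend to $0$. Call $(\nu,s)$ \emph{classical} if $\nu$ has finite order and $s$ is a positive integer. An element of $\mathbb I$ that vanishes at all classical points is zero.

\begin{proposition}\label{prop:interp}
The function $Z_\fa$ belongs to $\mathbb I$. Let $\fa$ run through representatives for the ideal classes of $\cO_{K,S}$. For a suitable choice of the sign, the function
\[
L_{p,S}(\phi)=\pm\bigl(\bN\fc-\phi(\fc)^{-1}\bigr)^{-1}\sum_\fa\phi(\fa)^{-1}Z_\fa(\phi)
\]
satisfies
\begin{equation}\label{eq:interp}
L_{p,S}(\widehat\psi)=\Omega_K^m\,\Gamma(m)^d\,\sE_P(\psi)\,L_S(\psi,0)
\end{equation}
at every classical point $\phi=\widehat\psi$ of weight $m$.
\end{proposition}

\begin{proof}
Choose a cocycle and a cycle in \eqref{eq:ZDelta}. Then $Z_\fa(\phi)$ is the pairing of $\mathbf 1_\cF\phi_S^{-1}\otimes\eta_\phi$ with a fixed element of $\cM(K_S^\circ)\otimes\bQ$. Write $T=T'\times T''$, where $T''$ is the part at the mixed primes. The factor of $\cG$ corresponding to $T'$ is multiplicative, so bounded functions on it are bounded measures on $T'$. Thus a locally analytic function of the $t_\sigma$ on $T''$, with fixed radius of analyticity, determines a bounded measure on $\cF\times T'$, and it does so continuously. Now $\nu$ is unramified at the mixed primes, and the coefficients of $\widehat\psi_0^{\,s}=\sum_is^i(m_0y_0)^i/i!$ tend to $0$ for a small enough radius. Hence $Z_\fa\in\mathbb I$.

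Let $\phi=\widehat\psi$ be classical, and put $h=\mathbf 1_{T^\times}\psi_P$. Then
\[
\eta_\phi=(-1)^{dm}\,\Omega_K^m\;h\prod_\sigma t_\sigma^{m-1}\,dt .
\]
By Lemma~\ref{lem:fourier}, the test function in \eqref{eq:ZDelta} acts on measures as $(-1)^{dm}\Omega_K^m\Gamma(m)^d\gamma_\varphi$, where $\varphi=\mathbf 1_\cF\psi_S^{-1}\otimes\hat h$. Proposition~\ref{prop:complex} gives
\[
Z_\fa(\phi)=\pm\,\Omega_K^m\Gamma(m)^d\sum_{\lambda\bmod U}f(\lambda)\,\psi_S(\lambda)^{-1}\hat h(\lambda)\,\psi(\lambda).
\]

As $\fa$ and $\lambda$ vary, $\lambda\fa^{-1}$ runs once through the fractional ideals of $\cO_{K,S}$ whose prime-to-$P$ part is contained in $\fc^{-1}$. After multiplication by $\psi(\fa)^{-1}$ and summation over $\fa$, the sum therefore becomes
\[
\bigl(\bN\fc-\psi(\fc)^{-1}\bigr)\,L_{S\cup P}(\psi,0)\sum_{x\in K_P^\times/\cO_P^\times}\hat h(x)\psi_P(x).
\]
By Tate's local functional equation, the last sum is $\sE_P(\psi)\prod_{w\in P}(1-\psi(w))^{-1}$.
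\end{proof}

The factor $\bN\fc-\phi(\fc)^{-1}$ vanishes neither at a classical point nor at $\phi=\chi^{-1}$. So $L_{p,S}$ is independent of $\fc$ and of the representatives $\fa$, and adding a prime $w$ to $S$ multiplies it by $1-\phi(w)$. For $K=k$ and $\chi\neq1$, choose $S$ so that no prime in $S\setminus V$ splits completely in $L$. The function of the introduction is
\begin{equation}\label{eq:primitive}
L_p(\phi)=L_{p,S}(\phi)\prod_{v\in S\setminus P^{\et}}(1-\phi(v))^{-1}.
\end{equation}
For general $K$ and $\chi$ we put
\[
\Lambda_S(\chi,y)=\sE_P(\chi^{-1})^{-1}\,L_{p,S}(\chi^{-1}\exp y).
\]
This is a non-zero convergent power series on a neighbourhood of $0$ in $\ft$. When $S$ is a set of primes of $k$, we use the same letter for the set of primes above it.

\begin{corollary}[Artin formalism]\label{cor:artin}
Let $\chi_i$ be characters of finite order of $G_{K_i}$ with $\sum_in_i\Ind_{K_i}^k\chi_i=0$. Then $\prod_i\Lambda_S(\chi_i,y)^{n_i}=1$, for every set $S$ of primes of $k$ for which all the factors are defined.
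\end{corollary}

\begin{proof}
Let $\psi$ be a Hecke character of $k$, and put $\psi_i=\chi_i^{-1}\cdot\psi\circ N_{K_i/k}$. Local constants are inductive in degree zero \cite[\S4]{De}. Hence $\sE_P(\psi_i)$ is the product of a constant depending only on $K_i$ and a quantity that is multiplicative in $\psi\otimes\Ind\chi_i^{-1}$. It follows that $\prod_i\sE_P(\psi_i)^{n_i}=\prod_i\sE_P(\chi_i^{-1})^{n_i}$. The other factors in \eqref{eq:interp} cancel, because $\sum_in_i[K_i:k]=0$ and complex $L$-functions are inductive. After clearing denominators, we have an identity in $\mathbb I$ that holds at all classical points, and therefore holds identically.
\end{proof}

\subsection{The order of vanishing}
Put $e_S(\chi)=\#\{w\in S:\chi_w=1\}$ for $\chi\neq1$, and $e_S(1)=r$.

\begin{proposition}\label{prop:order}
The series $\Lambda_S(\chi,y)$ vanishes to order at least $e_S(\chi)$ at $y=0$.
\end{proposition}

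\begin{proof}
If $\chi\neq1$, we may enlarge and renumber $S$ so that $\chi_{w_0}\neq1$; this multiplies $\Lambda_S$ by a unit. It suffices to bound the order along each line, so let $\phi=\chi^{-1}\exp(\varepsilon y)$ with $\varepsilon$ small. For $w\neq w_0$ with $\chi_w=1$, put
\[
\kappa_w(a)=(1-a)*\Bigl(\mathbf 1_{\cO_w}\,\frac{\phi_w^{-1}-1}{\varepsilon}\Bigr).
\]
On $\cO_w\cap a\cO_w$ this function is the constant $(\phi_w(a)^{-1}-1)/\varepsilon$. Thus $\kappa_w$ is a cocycle with values in $C_c(K_w)$. As $\varepsilon\to0$, the function $\kappa_w(a)$ converges uniformly, with fixed support, to a function $\kappa_w^0(a)$ which equals $-y_w(a)$ near $0$.

We have $\vartheta_w(a)-\varepsilon\kappa_w(a)=(1-a)*\mathbf 1_{\cO_w}$, so $\vartheta_w$ and $\varepsilon\kappa_w$ are cohomologous in $C_c(K_w)$. Moreover,
\[
C_c(K_{w_0}^\times)\otimes\bigotimes_{w\neq w_0}C_c(K_w)\subset C_c(K_S^\circ).
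\]
We may therefore replace each such $\vartheta_w$ by $\varepsilon\kappa_w$ in \eqref{eq:Z}. Computing with a fixed cocycle for $\Eis_\fa$ and a fixed cycle for $[U]$, we see that $\varepsilon^{-e_S(\chi)}Z_\fa(\phi)$ has a limit as $\varepsilon\to0$.
\end{proof}

We write $\Lambda_S^*(\chi,y)$ for the homogeneous part of degree $e_S(\chi)$ of $\Lambda_S(\chi,y)$.

\section{$\cL$-invariant}\label{sec:Linv}

In this section we combine the $\cL$-invariant and the regulators into one determinant, which is compatible with induction.

Let $S\supset P^{\et}$ be as before, and let $Y_K$ be the vector space with basis $\Sigma_K\sqcup S$. For $y\in\ft$ define $\lambda_\infty,\lambda_y\colon\bC_p\otimes U\to Y_K$ by
\[
\lambda_\infty(u)=\sum_\sigma\log|\sigma u|^2\cdot\sigma+\sum_w\log|u|_w\cdot w,\qquad
\lambda_y(u)=\sum_\sigma\log_p(\sigma u)\cdot\sigma+\sum_wy_w(u)\cdot w .
\]
Let $b$ be a linear combination of the $w\in S$ whose coefficients have non-zero sum. By Dirichlet's theorem, $\lambda_\infty$ induces an isomorphism onto $Y_K/\bC_pb$. Computing in this quotient, we put
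\[
\sR_{K,S}(y)=\det(\lambda_\infty^{-1}\lambda_y).
\]
This does not depend on $b$. Indeed, $y$ is trivial on $K^\times$, and on $\cO_P^\times$ it is a linear combination of the $\log_p\sigma$. So the image of $\lambda_y$, like that of $\lambda_\infty$, lies in the kernel of a linear form that equals $1$ on every $w\in S$. The determinant of either image together with $b$ is therefore proportional to the sum of the coefficients of $b$.

Now let $K/k$ be Galois with group $G$, let $S$ come from $k$, and choose $b$ to be $G$-invariant. For a representation $\rho$ of $G$ put
\[
\sR_S(\rho,y)=\det\bigl(\lambda_\infty^{-1}\lambda_y\bigm|\Hom_G(\rho,\bC_p\otimes U)\bigr).
\]

\begin{lemma}\label{lem:reg}
\begin{itemize}
\item[(i)] For $k\subset K'\subset K$ we have $\sR_S(\Ind_{K'}^k1,y)=\sR_{K',S}(y)$.
\item[(ii)] For any $K$, with complex regulator $R_K$, we have
\[
\sR_{K,S}(y_0)=\frac{R_{p,\Sigma}(K)}{R_K}\prod_{w\in S}\frac{-y_0(\varpi_w)}{\log\bN w}.
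\]
This is non-zero if and only if the $\Sigma$--Leopoldt conjecture holds for $K$.
\item[(iii)] Let $\chi\neq1$ be a character of $G$ with $\sR(\chi)\neq0$, and let $S$ be as in \eqref{eq:primitive}. Then
\[
\sR_S(\chi,y)\,L_S^*(\chi^{-1},0)=(-1)^e\cL(\chi,y)\prod_{v\in S\setminus V}(1-\chi^{-1}(v))\cdot\sR(\chi)\,L^*(\chi^{-1},0).
\]
\end{itemize}
\end{lemma}

\begin{proof}
For (i), map $Y_{K'}$ to $Y_K$ by $\sigma'\mapsto\sum_{\sigma|\sigma'}\sigma$ and $w'\mapsto\sum_{w|w'}[K_w:K'_{w'}]\,w$. This identifies $Y_{K'}$ with the $\Gal(K/K')$-invariants, compatibly with $\lambda_\infty$ and $\lambda_y$. Now use Frobenius reciprocity.

For (ii), both $\lambda_\infty$ and $\lambda_{y_0}$ take values in the hyperplane where the coefficients have sum zero. As $y_0$ is unramified on $S$, the map $\lambda_\infty^{-1}\lambda_{y_0}$ preserves $\bC_p\otimes\Delta$. Its determinant there is $R_{p,\Sigma}(K)/R_K$. On the quotient $\bC_p^S$ it is diagonal, with entries $-y_0(\varpi_w)/\log\bN w$, and these are non-zero by \eqref{eq:y0}.

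For (iii), use the basis $u_1,\dots,u_g,x_1,\dots,x_e$ of \S\ref{ss:general}. Both determinants are block triangular, and $\log|\cdot|_v=-\log\bN v\cdot\ord_v$. Hence
\[
\sR_S(\chi,y)=(-1)^e\,\sR(\chi)\,\cL(\chi,y)\Big/\prod_{v\in V}\log\bN v .
\]
The Euler factor at $v\in V$ contributes $\log\bN v$ to $L_S^*(\chi^{-1},0)$.
\end{proof}

\section{Leading term of the $p$-adic $L$-function}\label{sec:leading}

We first compute the leading term at the trivial character of an arbitrary $K$. The results of the introduction then follow from the Artin formalism.

\begin{theorem}\label{thm:zeta}
Let $K/k$ be any finite extension, and let $S\supset P^{\et}$ be a non-empty finite set of primes of $K$ disjoint from $P$. Then for all $y\in\ft$,
\[
\Lambda_S^*(1,y)=\sR_{K,S}(y)\,\zeta_{K,S}^*(0).
\]
\end{theorem}

\begin{proof}
Put $\kappa=\kappa^0_{w_1}\cup\dots\cup\kappa^0_{w_r}$, and let $\vartheta_{w_0}$ be formed with $\phi=1$. The proof of Proposition~\ref{prop:order} gives
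\begin{equation}\label{eq:limit}
\lim_{\varepsilon\to0}\varepsilon^{-r}Z_\fa(\exp\varepsilon y)=\bigl\langle\Eis_\fa\cup(\vartheta_{w_0}\cup\kappa\otimes\eta_1),[U]\bigr\rangle .
\end{equation}
Let $C^\flat\subset C_c(K_S)$ consist of the functions that are constant near $0$. The sequence
\begin{equation}\label{eq:flat}
0\longrightarrow C_c(K_S^\circ)\longrightarrow C^\flat\longrightarrow\bC_p\longrightarrow0
\end{equation}
is paired with \eqref{eq:measures} by means of $\eta_1$. The cochain $\mathbf 1_{\cO_{w_0}}\cup\kappa$ has values in $C^\flat$. Its coboundary is $\pm\vartheta_{w_0}\cup\kappa$, and its value at $0$ is $(-1)^ry_{w_1}\cup\dots\cup y_{w_r}$. So $\vartheta_{w_0}\cup\kappa$ is $\pm$ the image of $y_{w_1}\cup\dots\cup y_{w_r}$ under the connecting map of \eqref{eq:flat}.

We move the connecting map to $\Eis_\fa$ and apply Propositions~\ref{prop:boundary} and~\ref{prop:local}. This shows that \eqref{eq:limit} equals
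\[
\pm(\bN\fc-1)\,\sE_P(1)\,\bigl\langle\log_p\sigma_1\cup\dots\cup\log_p\sigma_d\cup y_{w_1}\cup\dots\cup y_{w_r},[U]\bigr\rangle .
\]
The last pairing is $w_K^{-1}$ times the determinant of these $d+r$ homomorphisms on an oriented basis of $U$ modulo torsion. Taking $b=w_0$, we see that this determinant is $\sR_{K,S}(y)R_S$, where $R_S$ is the complex $S$-regulator.

The result is the same for each of the $h_S$ ideal classes $\fa$. Since $\zeta^*_{K,S}(0)=-h_SR_S/w_K$, we obtain
\begin{equation}\label{eq:uptosign}
\Lambda_S^*(1,y)=\pm\,\sR_{K,S}(y)\,\zeta_{K,S}^*(0).
\end{equation}
We show in \S\ref{ss:sign} that the sign is $+$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:residue}]
By \eqref{eq:interp},
\[
\zeta_{K,p}(m)=\sE_P(1)\,\Lambda_S(1,my_0)\prod_{w\in S}\bigl(1-\exp(my_0(\varpi_w))\bigr)^{-1}.
\]
Combine Theorem~\ref{thm:zeta} with Lemma~\ref{lem:reg}(ii) and the formula $\zeta^*_{K,S}(0)=-h_KR_Kw_K^{-1}\prod_{w\in S}\log\bN w$.
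\end{proof}

Now let $K/k$ be Galois with group $G$. Let $S$ be a non-empty finite set of primes of $k$, disjoint from $P$, which contains $P^{\et}$ and the primes outside $P$ that ramify in $K$. By Brauer's theorem, every virtual character of $G$ has the form $\rho=\sum_in_i\Ind_{K_i}^k\chi_i$. By Corollary~\ref{cor:artin}, the meromorphic germ
\[
\Lambda_S(\rho,y)=\prod_i\Lambda_S(\chi_i,y)^{n_i}
\]
depends only on $\rho$. Put $e_S(\rho)=\sum_{v\in S}\dim\rho^{G_v}-\dim\rho^G$, which equals $\sum_in_ie_S(\chi_i)$.

\begin{theorem}\label{thm:artin}
Assume the $\Sigma$--Leopoldt conjecture for $K$. For every virtual character $\rho$ of $G$, the limit
\[
\Lambda_S^*(\rho,y)=\lim_{\varepsilon\to0}\varepsilon^{-e_S(\rho)}\Lambda_S(\rho,\varepsilon y)
\]
defines a rational function on $\ft$ which is finite and non-zero at $y_0$. If $\rho$ is a virtual permutation character, then
\[
\Lambda_S^*(\rho,y)=\sR_S(\rho,y)\,L_S^*(\rho^\vee,0).
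\]
If $\rho$ has rational values, this holds up to a root of unity independent of $y$.
\end{theorem}

\begin{proof}
Let $\chi$ be a character of $\Gal(K/K')$ of order $n$, cutting out the field $K''$. Then $\Ind_{K''}^{K'}1=\sum_{a\bmod n}\chi^a$. By Corollary~\ref{cor:artin}, Proposition~\ref{prop:order} and Theorem~\ref{thm:zeta},
\[
\prod_{a\bmod n}\Lambda_S^*(\chi^a,y)=\sR_{K'',S}(y)\,\zeta^*_{K'',S}(0).
\]
The $\Sigma$--Leopoldt conjecture passes from $K$ to $K''$, so the right side is non-zero at $y_0$ by Lemma~\ref{lem:reg}(ii). Each factor on the left is a polynomial, and hence each is non-zero at $y_0$. This proves the first assertion.

Similarly, $\sR_S(\rho,y_0)\neq0$ for every irreducible $\rho$. The ratio of the two sides of the formula is thus a homomorphism from the group of virtual characters to $\bC_p(\ft)^\times$. By Theorem~\ref{thm:zeta} and Lemma~\ref{lem:reg}(i), it is trivial on permutation characters. By Artin's induction theorem, a positive multiple of any rational-valued character is a virtual permutation character.
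\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $K=L$, and take $S$ as in \eqref{eq:primitive}. Then $e_S(\chi)=e$, and the same $S$ serves for all conjugates of $\chi$. Part (i) is Proposition~\ref{prop:order}, and part (ii) is the first assertion of Theorem~\ref{thm:artin}. By M\"obius inversion, the sum of the conjugates of $\chi$ is the virtual permutation character
\[
\sum_{k\subset K'\subset L}\mu([L:K'])\Ind_{K'}^k1 .
\]
Part (iii) now follows from Theorem~\ref{thm:artin}, Lemma~\ref{lem:reg}(iii) and \eqref{eq:primitive}.
\end{proof}

\subsection{The special case when $k$ is imaginary quadratic}\label{ss:sign}
It remains to determine the sign in \eqref{eq:uptosign}. It depends only on $d$ and $r$, so for each pair $(d,r)$ one example with non-zero right side suffices.

Choose a prime $q\neq p$ with $q\equiv1\bmod d$, and an imaginary quadratic field $k$ in which $p$ and $q$ are inert. Then $P^{\et}=\emptyset$ and $\ft=\bC_py_0$. Let $K\subset k(\mu_q)$ have degree $d$ over $k$. We first claim that for $S=\{q\}$ and every character $\chi$ of $\Gal(K/k)$,
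\begin{equation}\label{eq:kronecker}
\Lambda_S^*(\chi,y_0)=\sR_S(\chi,y_0)\,L_S^*(\chi^{-1},0).
\end{equation}
Here $e_S(\chi)=0$, and $L_S(\chi^{-1},s)$ has a simple zero at $s=0$.

On the elliptic curve $A_{\fa\fn}$ let $\theta=\Theta^{1/12}$, where $\Theta$ is the function of \cite[II.2.3]{dS} with divisor $12f$. Let $\lambda$ run through $\fc^{-1}\fa\fn$. For $m\geq3$ and a torsion point $x\notin D$ we have
\begin{align*}
\Gamma(m)\sum_\lambda f(\lambda)(\lambda-x)^{-m}&=-(d/dz)^m\log\theta(x),\\
\sum_\lambda f(\lambda)|\lambda-x|^{-2s}&=-s\log|\theta(x)|^2+O(s^2).
\end{align*}
The second identity is Kronecker's limit formula.

Apply Proposition~\ref{prop:complex} with $\Delta'=1$. By the first identity, $\Eis_\fa$ is given at level $\fn$ by $\pm(-d\log\theta)$, with the sign of that proposition, up to a form that is polynomial in $z$. Such a form pairs to zero with test functions supported on $T^\times$. Moreover, $\langle dF,h\,dt/t\rangle=\sum_x\hat h(x)F(x)$ by Lemma~\ref{lem:fourier}. Form $\varphi$ from $\psi=\chi^{-1}$ as in the proof of Proposition~\ref{prop:interp}, and put
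\[
\xi=w_k^{-1}\sum_\fa\sum_x\chi(\fa)\varphi(x)\otimes\theta(x).
\]
The computation in that proof, carried out in weight $0$ and for the complex $L$-function respectively, gives
\begin{align*}
(\bN\fc-\chi(\fc))\,L_{p,S}(\chi^{-1})&=-\log_p\xi,\\
(\bN\fc-\chi(\fc))\,\sE_P(\chi^{-1})\,L_S'(\chi^{-1},0)&=-\log|\xi|^2 .
\end{align*}
By the theory of elliptic units \cite[II.2.3--2.5]{dS}, the element $\xi$ lies in the line $(\bC_p\otimes\cO_{K,S}^\times)^\chi$. This proves \eqref{eq:kronecker}.

Adding a prime $v\nmid pq$ to $S$ multiplies both sides of \eqref{eq:kronecker} by the same factor. This factor is $1-\chi^{-1}(v)$ if $\chi(v)\neq1$, and $-y_0(\varpi_v)$ if $\chi(v)=1$. Add $r$ primes that are inert in $K/k$, so that exactly $r+1$ primes of $K$ lie above $S$. The product of \eqref{eq:kronecker} over all $\chi$ is then \eqref{eq:uptosign} with the sign $+$, by Corollary~\ref{cor:artin} and Lemma~\ref{lem:reg}(i). Its right side is non-zero, because Brumer's theorem \cite{Br} gives $R_{p,\Sigma}(K)\neq0$ for abelian extensions of imaginary quadratic fields. This completes the proof of Theorem~\ref{thm:zeta}.

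\appendix

\section{The $\Sigma$--Leopoldt conjecture for quartic CM fields}

In this appendix we supply the transcendence input for Theorem~\ref{thm:quartic}. We use two published results.
\begin{itemize}
\item The theorem of Baker and Brumer \cite{Br}: the map $\log_p\colon\overline\bQ\otimes\overline\bZ^\times\to\bC_p$ is injective.
\item Roy's strong six exponentials theorem \cite{Ro}: consider a $2\times3$ matrix whose entries are $\overline\bQ$-linear combinations of $p$-adic logarithms of algebraic numbers. If its rows and its columns are linearly independent over $\overline\bQ$, then it has rank $2$.
\end{itemize}
Betina and Hsieh \cite[Appendix]{BH} used Roy's theorem to find \emph{some} ordinary CM type of a quartic field with non-zero regulator. At the primes considered here, $G_{\bQ_p}$ permutes the CM types, and this allows us to treat a prescribed one.

\begin{proposition}\label{prop:leopoldt}
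Let $[k:\bQ]=4$, and suppose that $L$ contains no CM field larger than $k$. Suppose that some $\gamma\in G_{\bQ_p(\chi)}$ fixes one element $\sigma_1$ of $\Sigma$ and carries the other element $\sigma_2$ to $\bar\sigma_2$. Then the $\Sigma$--Leopoldt conjecture holds for $L$.
\end{proposition}

In the setting of Theorem~\ref{thm:quartic}, any $\gamma\in G_{\bQ_p(\chi)}$ that acts non-trivially on $k_\fq$ has this property.

\begin{proof}
The unit group of $k$ has rank one, so the trivial character causes no difficulty. The hypotheses pass to every non-trivial power of $\chi$. It therefore suffices to prove that $\sR(\chi)\neq0$.

Let $u_1,u_2$ be a basis of $(\bQ(\chi)\otimes\cO_L^\times)^\chi$. For each of the four embeddings $\tau$ of $k$, choose an extension $\tilde\tau$ to $L$, and let $c_\tau$ be the column $(\log_p\tilde\tau u_i)_i$. By the Baker--Brumer theorem, the two entries of each $c_\tau$ are linearly independent over $\overline\bQ$.

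We claim that the four columns are linearly independent over $\overline\bQ$. Let $M=\Ind_k^\bQ\chi$, with basis indexed by the $\tilde\tau$. Let $M_0$ be the kernel of the $G_\bQ$-equivariant map
\[
M\longrightarrow(\overline\bQ\otimes\overline\bZ^\times)^2,\qquad\tilde\tau\longmapsto(\tilde\tau u_1,\tilde\tau u_2).
\]
By the Baker--Brumer theorem, $M_0$ is the space of linear relations among the columns. By Dirichlet's theorem, the composite of this map with $\log|\cdot|$ is injective on the two-dimensional subspace fixed by complex conjugation. Since $M_0$ is Galois stable, every complex conjugation acts on $M_0$ by $-1$.

Suppose that $M_0\neq0$. Its projection to $\Ind_k^{k^+}\chi$ is then a non-zero totally odd subrepresentation. This must be a line, since complex conjugation has trace zero on $\Ind_k^{k^+}\chi$. So $\chi$ extends to a totally odd character of $G_{k^+}$, and $L$ is a CM field. This contradicts the hypothesis, and the claim follows.

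Finally, suppose that $c_{\sigma_1}$ and $c_{\sigma_2}$ are proportional over $\bC_p$. The automorphism $\gamma$ carries $c_\tau$ to a non-zero multiple of $c_{\gamma\tau}$. Hence $c_{\sigma_1}$ and $c_{\bar\sigma_2}$ are also proportional. The matrix $(c_{\sigma_1},c_{\sigma_2},c_{\bar\sigma_2})$ then has rank one, which contradicts Roy's theorem.
\end{proof}

\end{document}
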